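# Linear images of $\mathrm{Out}(F_n)$: Real rank and actions on Hadamard manifolds

Claude

*Autonomous unpublished manuscript*

## Contents

1. Introduction
2. Preliminaries
3. Energy
4. The spreading theorem
5. Transvection groups with finite image
6. Transvection groups with infinite image
7. The alternative for linear images

## 1. Introduction

A homomorphism to a Lie group is *bounded* if its image has compact closure. By the superrigidity theorem of G. Margulis [Mar], a lattice in a simple Lie group of real rank at least two has no unbounded homomorphism to a semisimple Lie group of smaller real rank. The dimension of the target plays no part. For example, if $n\ge3$ and $p<n-1$, then every homomorphism from a finite index subgroup of $SL(n;\mathbb Z)$ to $Sp(p,q)$ is bounded, however large $q$ may be.

The subgroups of $\mathrm{Out}(F_n)$ have much in common with those of a lattice. M. Bestvina, M. Feighn and M. Handel proved that they satisfy the Tits alternative [BFH1], [BFH2]. They also found a difference: solvable subgroups are virtually abelian [BFH3], so $\mathrm{Out}(F_n)$ does not contain the Heisenberg group.

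Less is known about the linear images of $\mathrm{Out}(F_n)$. No representation is faithful when $n>3$ [FP]. On the other hand, F. Grunewald and A. Lubotzky [GL] obtained many arithmetic quotients of finite index subgroups from the homology of finite covers of a graph. There are classification theorems for representations of small dimension [PR], [Kie], and fixed point theorems for CAT(0) spaces of small dimension [Bri2], but these do not apply to general finite index subgroups. Two results that hold in all dimensions are property (T) [KNO], [KKN] and L. Hanany's theorem [Han1] that inner automorphisms are virtually unipotent in every complex representation of $\mathrm{Aut}(F_n)$, $n\geq 3$.

We prove the analog for $\mathrm{Out}(F_n)$ of the rank theorem above. In the following statements, $n_0$ and $\varepsilon>0$ are absolute constants and
$$r(n)=\lceil 2^{\varepsilon\sqrt n}\rceil .$$
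*We assume that $n\ge n_0$ and that $\Gamma$ is a subgroup of any finite index in $\mathrm{Out}(F_n)$ or $\mathrm{Aut}(F_n)$.*

THEOREM 1.0.1. *Every homomorphism from $\Gamma$ to a connected semisimple Lie group with finite center and real rank less than $n-2$ is bounded.*

The number $n-2$ is sharp (Example 7.0.1). To our knowledge the theorem is new already for the groups $Sp(q,1)$, about which property (T) says nothing. It goes together with an alternative that holds for all linear images.

THEOREM 1.0.2. *Suppose that $\rho:\Gamma\to GL(d;\mathbb R)$ is unbounded. Then at least one of the following holds.*

1. *$\rho(\Gamma)$ contains a Heisenberg group of unipotent matrices.*
2. *$\rho(\Gamma)$ contains a direct product of $r(n)$ nonabelian free groups, and its Zariski closure has real rank at least $r(n)$.*

COROLLARY 1.0.3. *No infinite word hyperbolic quotient of $\Gamma$ is a discrete subgroup of any $GL(d;\mathbb R)$. Every homomorphism from $\Gamma$ to a cocompact lattice in a connected semisimple Lie group with finite center and real rank less than $r(n)$ has finite image.*

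The method does not require a linear target.

THEOREM 1.0.4. *Suppose that $M$ is a closed Riemannian manifold of nonpositive curvature and that $\pi_1(M)$ does not contain $\mathbb Z^{r(n)}$. Then every homomorphism $\Gamma\to\pi_1(M)$ is trivial.*

These results fall short of a full superrigidity theorem, which would identify the Zariski dense representations with those that come from finite covers. In particular, we do not know whether the first alternative of Theorem 1.0.2 always holds. The constant $n_0$ that we obtain is very large. Some restriction on $n$ is needed, since $\mathrm{Out}(F_3)$ virtually maps onto a nonabelian free group [GL].

Our main tool is a theorem about arbitrary actions on Hadamard manifolds. If $F_n=A*B$, let $\mathrm{Aut}(A,B)$ be the group of automorphisms that preserve $A$ and are the identity on $B$. Given an action of $\Gamma\subset \mathrm{Aut}(F_n)$, call $A$ *active* if $\Gamma\cap\mathrm{Aut}(A,B)$ has no fixed point for some choice of $B$. Call free factors $A$ and $A'$ *independent* if $F_n=A*A'*C$ for some $C$.

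THEOREM 4.0.1 (Spreading Theorem). *Suppose that $n\ge n_0$ and that a finite index subgroup $\Gamma$ of $\mathrm{Aut}(F_n)$ acts by isometries on a Hadamard manifold without a fixed point. Then there are $r(n)$ pairwise independent active free factors, all of the same rank $k$, where $7\le k\le n-3$.*

Here is the idea. Induce the action to $\mathrm{Aut}(F_n)$, and define the energy of a point to be the sum of its squared displacements under the Nielsen generators. A symmetric point that is nearly critical for this energy is also nearly critical for the energy of each coordinate free factor. The spectral gap of [KKN] then forces almost all of the energy onto the active factors.

This does not yet produce many active factors. If the index of $\Gamma$ is large, the active factors could form a very sparse set that carries all of the energy. To exclude this we pad the letters of a basis with random words in the other letters. Each Nielsen move is then replaced by five moves that almost never meet an active factor. Averaging over the padding gives a nearby point of much smaller energy, which convexity forbids.

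The remainder of the proof divides according to the behavior of the groups of transvections $x\mapsto xw$. If these have finite image, then the automorphism groups of independent factors have images that virtually commute (Section 5). The spreading theorem then supplies $r(n)$ commuting unbounded subgroups. If some transvection group has infinite image, then the homology of a finite cover appears in the Lie algebra of the target, and we descend through a chain of parabolic subgroups (Section 6). The two cases are combined in Section 7.

Several ideas are borrowed. The sorting of pairs of generators by their supports in Lemma 3.2.1 is that of M. Kaluba, D. Kielak and P. Nowak [KKN]; see [FSS] for a related use of energy and commuting generators in Hilbert space. The transfer of a spectral gap to a Hadamard manifold through a tangent space goes back to M.-T. Wang [Wan] and M. Gromov [Gro]. Commuting conjugates are used to prove fixed point theorems by M. Bridson [Bri2]. The spectral gap that we quote has a computer-assisted proof. The recent preprint [Han1] is used only in Section 6; Theorems 1.0.4 and 4.0.1 do not depend on it.

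## 2. Preliminaries

A finite index subgroup of $\mathrm{Out}(F_n)$ is a quotient of its preimage in $\mathrm{Aut}(F_n)$. *From now on, $\Gamma$ is a finite index subgroup of $\mathrm{Aut}(F_n)$.*

2.1. *Nielsen moves and transvections.* Fix a basis $a_1,\dots,a_n$ of $F_n$, whose members we call *letters*. For $J\subset\{1,\dots,n\}$ let $F_J=\langle a_j:j\in J\rangle$. We identify an automorphism $\omega$ with the ordered basis $(\omega(a_1),\dots,\omega(a_n))$.

A *Nielsen move* with *support* $\{i,j\}$ is an automorphism that sends $a_i$ to $a_ia_j^{\pm1}$ or $a_j^{\pm1}a_i$ and fixes the other letters. If $s$ is a Nielsen move, then the basis $\omega s$ is obtained from $\omega$ by multiplying one entry by another entry or its inverse.

Let $S_J$ be the set of Nielsen moves with support in $J$. If $|J|=k$, then $S_J$ has $4k(k-1)$ elements and generates a copy $\Lambda_J$ of the index two subgroup $\mathrm{SAut}(F_k)$ of $\mathrm{Aut}(F_k)$. Let $W$ be the finite group of automorphisms that permute and invert the letters. The Nielsen moves and $W$ generate $\mathrm{Aut}(F_n)$. The elements of $W$ that fix the letters outside $J$ act transitively on $S_J$ by conjugation.

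Suppose that $x$ is a member of some basis and that $A$ is generated by $k$ of the other members. For $w\in A$, the *transvection* $\tau_w$ sends $x$ to $xw$ and fixes the rest of the basis. The map $w\mapsto\tau_w$ is a homomorphism. Its image $T(x,A)$ is a *transvection group of rank $k$*. Multiplication on the left is included, since $x$ may be replaced by $x^{-1}$. Every transvection group lies in one of rank $n-1$. If $\phi\in\mathrm{Aut}(A)$ is extended by the identity on the rest of the basis, then $\phi\tau_w\phi^{-1}=\tau_{\phi(w)}$.

The next lemma is a standard consequence of Whitehead's peak reduction; see [McC].

LEMMA 2.1.1. *Suppose that $F_n=A*B$ and choose a basis for $B$. The group of automorphisms that are the identity on $A$ is generated by $\mathrm{Aut}(B,A)$ and the groups $T(x^{\pm1},A)$, where $x$ runs over this basis.*

2.2. *Hadamard manifolds.* A *Hadamard manifold* $X$ is a complete, simply connected Riemannian manifold of nonpositive curvature. All actions are by isometries. We write $\log_p$ for the inverse of the exponential map at $p$ and use the following facts [BH], [Stu].

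(H1) The map $\log_p$ does not increase distances. A group with a bounded orbit has a fixed point. If it fixes $p$, then its fixed set is the exponential of its fixed subspace in $T_pX$.

(H2) For an isometry $s$, the function $x\mapsto d(x,sx)^2$ is smooth and convex. Its gradient is $-2(\log_x sx+\log_x s^{-1}x)$.

(H3) A finite family of points has a barycenter, which is equivariant under isometries. It satisfies $d(\mathrm{bar}_i\,x_i,\mathrm{bar}_i\,y_i)\le \mathrm{avg}_i\,d(x_i,y_i)$.

(H4) Suppose that the vertices of a $q$-cube are mapped to $X$ so that adjacent vertices are at distance $D$. Then the mean squared distance between opposite vertices is at most $qD^2$.

Property (H4) is Enflo's inequality [Enf]. It follows by induction from the fact that the sum of the squares of the diagonals of a quadrilateral in $X$ is at most the sum of the squares of its sides.

By (H1), a group has a fixed point if a finite index subgroup does. Also, a subgroup of $GL(d;\mathbb R)$ is bounded if and only if it has a fixed point in the Hadamard manifold $GL(d;\mathbb R)/O(d)$.

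2.3. *The spectral gap.* We need property (T) in the following quantitative form.

THEOREM 2.3.1 ([KKN, §4]). *There is $\kappa>0$ with the following property. If $|J|=k\ge7$, if $\Lambda_J$ acts orthogonally on a Hilbert space and if $v$ is orthogonal to the invariant vectors, then*
$$\sum_{s\in S_J}\|sv-v\|^2\ge 2\kappa k\|v\|^2 .$$

*Definition* 2.3.2. If $\Lambda_J$ acts on a Hadamard manifold, let
$$E_J(x)=\sum_{s\in S_J}d(x,sx)^2,\qquad \xi_J(x)=\sum_{s\in S_J}\log_x sx .$$
By (H2), the *energy* $E_J$ is convex and has gradient $-4\xi_J$. Thus for all $x$ and $y$,
$$(*)\qquad E_J(y)\ge E_J(x)-4\|\xi_J(x)\|\,d(x,y).$$

COROLLARY 2.3.3. *If $|J|=k\ge 7$ and $\Lambda_J$ has a fixed point, then $E_J(x)\le \frac{8}{\kappa k}\|\xi_J(x)\|^2$ for all $x$.*

*Proof.* Let $p$ be the fixed point nearest to $x$ and let $v=\log_px$. By (H1), $v$ is orthogonal to the invariant vectors and $d(x,sx)\ge\|sv-v\|$. Hence $E_J(x)\ge2\kappa k\|v\|^2$. Applying $(*)$ with $y=p$ gives $E_J(x)\le4\|\xi_J(x)\|\,\|v\|$. Square this inequality and eliminate $\|v\|$. □

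## 3. Energy

*Throughout this section and the next, $\Gamma$ acts on a Hadamard manifold $X$.*

3.1. *The induced action.* Give the finite set $\Omega=\Gamma\backslash\mathrm{Aut}(F_n)$ the uniform probability measure. Norms of functions on $\Omega$ are $L^2$ norms. Let $\mathcal X$ be the space of maps $x:\mathrm{Aut}(F_n)\to X$ that satisfy $x(\gamma\omega)=\gamma x(\omega)$ for $\gamma\in\Gamma$, with the metric
$$d(x,y)^2=\mathrm{avg}_{\omega\in\Omega}\,d(x(\omega),y(\omega))^2 .$$
This is a rescaled product of copies of $X$, and so is a Hadamard manifold. The group $\mathrm{Aut}(F_n)$ acts on it by $(gx)(\omega)=x(\omega g)$. A fixed point of this action is a constant map whose value is fixed by $\Gamma$.

We apply Definition 2.3.2 to $\mathcal X$, and omit the subscript when $J=\{1,\dots,n\}$. If $x$ is fixed by $W$, then all Nielsen moves displace $x$ by the same distance $D$, and $E_J(x)=4k(k-1)D^2$ when $|J|=k$.

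*Definition* 3.1.1. A point $x\in\mathcal X$ is *slow* if it is fixed by $W$, if $D>0$ and if $\|\xi(x)\|^2\le 8E(x)$.

LEMMA 3.1.2. *If $\Gamma$ has no fixed point in $X$, then there is a slow point.*

*Proof.* Suppose that there is none. Follow the downward gradient flow of $E$ from a fixed point of $W$. Since $E$ is $W$-invariant, the flow line consists of fixed points of $W$. While $E>0$ we have $\|\nabla E\|\geq2\sqrt E$, and so
$$-\frac{d}{dt}\sqrt E=\frac{\|\nabla E\|^2}{2\sqrt E}\ge\|\nabla E\| .$$
The flow line therefore has finite length and converges to a critical point. This point is fixed by $W$ and is not slow, so it has $D=0$. It is then fixed by $\mathrm{Aut}(F_n)$, a contradiction. □

3.2. *Estimates at a slow point.* For the rest of this section $x$ is slow. The first lemma says that slowness passes to coordinate free factors.

LEMMA 3.2.1. *$\|\xi_J(x)\|^2\le8E_J(x)$ whenever $|J|\ge2$.*

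*Proof.* Write $\xi_{ij}$ for $\xi_{\{i,j\}}(x)$. Then $\xi_J(x)$ is the sum of the $\xi_{ij}$ over the pairs in $J$. Since $W$ fixes $x$, the inner product of two of these vectors is
$$\alpha=\|\xi_{12}\|^2,\qquad \beta=\langle\xi_{12},\xi_{13}\rangle\qquad\text{or}\qquad \gamma=\langle\xi_{12},\xi_{34}\rangle,$$
according to whether the pairs share two indices, one or none.

We claim that $\gamma\ge0$. Each $t\in S_{\{3,4\}}$ commutes with $S_{\{1,2\}}$, so the convex function $E_{\{1,2\}}$ has the same value at $x$ and $tx$. Its derivative at $x$ in the direction of $tx$ is therefore nonpositive. That is, $\langle\xi_{12},\log_xtx\rangle\ge0$. Summing over $t$ proves the claim.

If $|J|=k$, then $\|\xi_J(x)\|^2=\binom k2Q(k)$, where
$$Q(k)=\alpha+2(k-2)\beta+\tfrac12(k-2)(k-3)\gamma .$$
Since $8E_J(x)=\binom k2\cdot 64D^2$, we must show that $Q(k)\le64D^2$. This holds for $k=2$ because $\xi_{12}$ is a sum of eight vectors of length $D$. It holds for $k=n$ because $x$ is slow. By the claim $Q$ is convex, so it holds for all $k$ in between. □

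COROLLARY 3.2.2. *If $|J|=k\geq 2$ and $d(x,y)\le kD/20$, then $E_J(y)\ge\frac12E_J(x)$.*

*Proof.* We have $kD\le\sqrt{E_J(x)/2}$. Lemma 3.2.1 therefore gives $4\|\xi_J(x)\|\,d(x,y)\le\frac25E_J(x)$, and $(*)$ applies. □

For a Nielsen move $s$ define $f_s(\omega)=d(x(\omega),x(\omega s))$. This is a function on $\Omega$ of norm $D$. The set of active free factors is $\Gamma$-invariant, so we may define
$$\Omega_J=\{\omega\in\Omega:\ \omega(F_J)\text{ is not active}\}.$$
The next lemma shows that little of the energy lies on $\Omega_J$.

LEMMA 3.2.3. *If $|J|=k\ge7$ and $s\in S_J$, then $\|f_s1_{\Omega_J}\|\le 8D/\sqrt{\kappa k}$.*

*Proof.* The set $\Omega_J$ is invariant under right multiplication by $\Lambda_J$. Thus $\Lambda_J$ acts on the factor $\mathcal X_J$ of $\mathcal X$ that corresponds to $\Omega_J$.

This action has a fixed point. Indeed, choose a representative $\omega$ for each double coset $\Gamma\omega\Lambda_J$ over $\Omega_J$. Since $\omega(F_J)$ is not active, $\Gamma\cap\omega\Lambda_J\omega^{-1}$ fixes some $p_\omega\in X$. The map $\gamma\omega\lambda\mapsto\gamma p_\omega$ is well defined and is fixed by $\Lambda_J$.

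Apply Corollary 2.3.3 to the component of $x$ in $\mathcal X_J$. The resulting vector $\xi_J$ is a component of $\xi_J(x)$, so Lemma 3.2.1 gives
$$\sum_{s\in S_J}\|f_s1_{\Omega_J}\|^2\le\frac8{\kappa k}\|\xi_J(x)\|^2\le\frac{64}{\kappa k}\,|S_J|\,D^2 .$$
The elements of $W$ that fix the letters outside $J$ preserve $x$ and $\Omega_J$. The terms on the left are therefore equal. □

LEMMA 3.2.4. *A product of $q$ Nielsen moves with disjoint supports displaces $x$ by at most $\sqrt q\,D$.*

*Proof.* The moves $s_1,\dots,s_q$ commute. The points $s_1^{e_1}\cdots s_q^{e_q}x$ with $e_i\in\{0,1\}$ thus form a cube whose edges have length $D$. The length of each diagonal is the displacement of $x$ under some $s_1^{\pm1}\cdots s_q^{\pm1}$. These elements are conjugate under $W$, so all diagonals have the same length. Now apply (H4). □

## 4. The spreading theorem

In this section we prove the following theorem, on which the other results depend.

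THEOREM 4.0.1. *Suppose that $n\ge n_0$ and that $\Gamma$ has no fixed point in $X$. Then there are $r(n)$ pairwise independent active free factors, all of the same rank $k$, where $7\le k\le n-3$.*

Fix an integer $K\ge 14400$ such that $\kappa K\ge25600$. For $n\ge 5K$, let $h$ be the largest power of two with $5Kh^2\le n$. Let $k=Kh$ and $I=\{1,\dots,k\}$. Then $7\le k\le n-3$ and
$$(**)\qquad 6\sqrt{kh}\le \frac k{20},\qquad \frac 8{\sqrt{\kappa k}}\le\frac1{20},\qquad \frac{2kh}{n-k}\le\frac12 .$$

The theorem follows from the next proposition.

PROPOSITION 4.0.2. *Suppose that $x$ is slow and that every family of pairwise independent active factors of rank $k$ has at most $2^h/(1600k)$ members. Then there is $y\in\mathcal X$ such that $d(x,y)\le kD/20$ and such that $d(y,sy)\le D/2$ for all $s\in S_I$.*

*Proof of Theorem* 4.0.1. By Lemma 3.1.2 there is a slow point $x$. A point $y$ as in the proposition would satisfy $E_I(y)\le\frac14E_I(x)$, contrary to Corollary 3.2.2. Hence there are more than $2^h/(1600Kh)$ pairwise independent active factors of rank $k$. Since $h>\sqrt{n/(20K)}$, this number exceeds $r(n)$ if $\varepsilon=1/\sqrt{80K}$ and $n$ is large. □

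We also take $n_0$ so large that $r(n)\ge n-2$ for $n\ge n_0$.

We now describe the padding. Choose $2k$ disjoint sets of $h$ letters from $a_{k+1},\dots,a_n$. Call them *blocks* and denote their union by $Z$. Assign two blocks to each $i\in I$, and let $b_i$ and $c_i$ be the products of the letters in these two blocks.

Starting with the standard basis, multiply the entries of each block together in pairs, then multiply the products together in pairs, and so on. Each product takes the place of its first factor. The $l^{\text{th}}$ round consists of $2kh/2^l$ Nielsen moves with disjoint supports, and after $\log_2h$ rounds every $b_i$ and $c_i$ is an entry. In two more rounds, of $k$ moves each, replace $a_i$ by $b_ia_ic_i$ for all $i\in I$. Call the resulting basis $g$. Lemma 3.2.4 and $(**)$ imply that a slow point $x$ satisfies
$$(***)\qquad d(x,gx)\le\Big(\sum_{l\ge1}\sqrt{2kh/2^l}+2\sqrt k\Big)D\le6\sqrt{kh}\,D\le \frac{kD}{20}.$$

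*Definition* 4.0.3. A free factor is *scattered* if it is generated by words $u_1,\dots,u_k$ in the letters of $\{a_1,\dots,a_k\}\cup Z$ with the following property. For each $l$ there is a block, every letter of which occurs exactly once in $u_l$ and does not occur in the other words. We call this the *private block* of $u_l$.

LEMMA 4.0.4. *For each $s\in S_I$ there are bases $g=g_0,g_1,\dots,g_5=sg$, sets $J_j$ of size $k$ and moves $s_j\in S_{J_j}$ such that $g_j=g_{j-1}s_j$ and $g_{j-1}(F_{J_j})$ is scattered for $1\le j\le5$.*

*Proof.* Suppose at first that $s$ sends $a_1$ to $a_1a_2$. The bases $g$ and $sg$ differ only in their first entries. Change this entry in five steps:
$$b_1a_1c_1\to b_1a_1\to b_1a_1b_2^{-1}\to b_1a_1a_2c_2\to b_1a_1a_2\to b_1a_1a_2c_1 .$$
Each step multiplies by another entry or its inverse, and so is a Nielsen move $s_j$. Let $J_j$ be the union of the support of $s_j$ with $\{3,\dots,k\}$. Then $g_{j-1}(F_{J_j})$ is generated by the words $b_la_lc_l$ with $3\le l\le k$, whose private blocks are those of the $b_l$, together with the following two words.

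| $j$ | words | private blocks |
|---|---|---|
| 1 | $b_1a_1,\ \ c_1$ | $b_1,\ c_1$ |
| 2 | $b_1a_1,\ \ b_2$ | $b_1,\ b_2$ |
| 3 | $b_1a_1b_2^{-1},\ \ b_2a_2c_2$ | $b_1,\ c_2$ |
| 4 | $b_1a_1a_2,\ \ c_2$ | $b_1,\ c_2$ |
| 5 | $b_1a_1a_2,\ \ c_1$ | $b_1,\ c_1$ |

For the other moves, note that $(b_ia_ic_i)^{-1}$ is $a_i^{-1}$ padded by the same two blocks in the opposite order, and that multiplying a word on the left amounts to multiplying its inverse on the right. Definition 4.0.3 takes no account of the order or the signs of the letters in a block. The same five steps therefore apply to every $s\in S_I$. □

Let $\Sigma\subset W$ be the group of permutations of $a_{k+1},\dots,a_n$. It is essential that the following estimate hold for every $\omega$, and not only on average.

LEMMA 4.0.5. *Assume the hypothesis on active factors in Proposition 4.0.2. If $A$ is scattered and $\omega\in\mathrm{Aut}(F_n)$, then $\omega\sigma(A)$ is active for at most $1/400$ of the elements $\sigma\in\Sigma$.*

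*Proof.* Say that $\sigma$ and $\sigma'$ are *transverse* if $\sigma P\not\subset\sigma'Z$ and $\sigma'P\not\subset\sigma Z$ for every block $P$. In that case each of the $2k$ words $\sigma(u_l)$, $\sigma'(u_l)$ has a letter that occurs in it exactly once and occurs in none of the others. Replacing these $2k$ letters by the corresponding words gives a basis of $F_n$. Hence $\sigma(A)$ and $\sigma'(A)$ are independent, and so are their images under $\omega$.

Fix $\sigma'$ and choose $\sigma$ at random. By $(**)$, each of the $4k$ inclusions above has probability at most $(|Z|/(n-k))^h\le2^{-h}$. Thus $\sigma$ fails to be transverse to $\sigma'$ with probability at most $4k2^{-h}$.

Let $\Sigma'$ be the set of $\sigma$ for which $\omega\sigma(A)$ is active, and choose a maximal pairwise transverse subset of $\Sigma'$. This subset has at most $2^h/(1600k)$ members. Every element of $\Sigma'$ fails to be transverse to one of them, so $|\Sigma'|/|\Sigma|\le1/400$. □

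*Proof of Proposition* 4.0.2. Define $y\in\mathcal X$ by
$$y(\omega)=\mathrm{bar}_{\sigma\in\Sigma}\ x(\omega\sigma g).$$
Since $x(\omega\sigma)=x(\omega)$, property (H3) gives
$$d(x(\omega),y(\omega))\le\mathrm{avg}_\sigma\, d(x(\omega\sigma),x(\omega\sigma g)).$$
Right multiplication preserves the measure on $\Omega$. Taking norms and using $(***)$, we get $d(x,y)\le d(x,gx)\le kD/20$.

Suppose that $s\in S_I$. Since $s$ commutes with $\Sigma$, property (H3) and Lemma 4.0.4 give
$$d(y(\omega),y(\omega s))\le\mathrm{avg}_\sigma\, d(x(\omega\sigma g),x(\omega\sigma sg))\le\sum_{j=1}^5\mathrm{avg}_\sigma\, f_{s_j}(\omega\sigma g_{j-1}).$$
It suffices to show that each of the five terms, as a function of $\omega$, has norm at most $D/10$.

Write $f_{s_j}=f'+f''$, where $f'$ is supported on $\Omega_{J_j}$ and $f''$ on its complement. By Lemma 3.2.3 and $(**)$, the contribution of $f'$ has norm at most $\|f'\|\le D/20$. The value $f''(\omega\sigma g_{j-1})$ is zero unless $\omega\sigma g_{j-1}(F_{J_j})$ is active. Lemma 4.0.5 and the Cauchy–Schwarz inequality therefore imply that
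$$\big(\mathrm{avg}_\sigma\, f''(\omega\sigma g_{j-1})\big)^2\le\tfrac1{400}\,\mathrm{avg}_\sigma\, f''(\omega\sigma g_{j-1})^2$$
for every $\omega$. Averaging over $\omega$ shows that the contribution of $f''$ has norm at most $\|f''\|/20\le D/20$. □

## 5. Transvection groups with finite image

The main result of this section converts independent factors into commuting subgroups.

PROPOSITION 5.0.1. *Suppose that $n\ge n_0$ and that $\rho:\Gamma\to\mathrm{Isom}(X)$ is an action on a Hadamard manifold without a fixed point. Suppose further that $\rho(T\cap\Gamma)$ is finite for every transvection group $T$ of rank at most $n-3$. Then $\rho(\Gamma)$ contains $r(n)$ pairwise commuting subgroups, each of which has property* (T) *and has no fixed point.*

The groups $\mathrm{Aut}(A,B)$ and $\mathrm{Aut}(A',B')$ of independent factors commute only for suitable $B$ and $B'$. The following lemma shows that the choice of complement does not matter.

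LEMMA 5.0.2. *Assume that $\Gamma$ is normal in $\mathrm{Aut}(F_n)$, that $\rho$ is as above and that $F_n=A*B=A*B'$, where $A$ has rank at most $n-3$. Then $\rho(\Gamma\cap\mathrm{Aut}(A,B))$ and $\rho(\Gamma\cap\mathrm{Aut}(A,B'))$ have a common finite index subgroup.*

*Proof.* Let $N$ be the intersection of the finitely many conjugates of $\mathrm{Ker}(\rho)$ in $\mathrm{Aut}(F_n)$. Every transvection group of rank at most $n-3$ has finite image in $\mathrm{Aut}(F_n)/N$.

The groups $T(x^{\pm1},A)$ of Lemma 2.1.1 are normalized by $\mathrm{Aut}(A,B)$. Some finite index subgroup $\Delta$ of $\Gamma\cap\mathrm{Aut}(A,B)$ therefore centralizes all of them modulo $N$. It also centralizes $\mathrm{Aut}(B,A)$. By Lemma 2.1.1, $\Delta$ commutes modulo $N$ with every automorphism that is the identity on $A$.

Choose such an automorphism $\phi$ with $\phi(B)=B'$. Then $\phi\Delta\phi^{-1}$ has finite index in $\Gamma\cap\mathrm{Aut}(A,B')$, and $\rho(\phi\Delta\phi^{-1})=\rho(\Delta)$. □

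*Proof of Proposition* 5.0.1. We may assume that $\Gamma$ is normal. Let $A_1,\dots,A_{r(n)}$ be given by Theorem 4.0.1. Choose $B_i$ so that $\Delta_i=\rho(\Gamma\cap\mathrm{Aut}(A_i,B_i))$ has no fixed point. By Theorem 2.3.1, $\Delta_i$ has property (T).

For $i\ne j$ write $F_n=A_i*A_j*C$. The groups $\mathrm{Aut}(A_i,A_j*C)$ and $\mathrm{Aut}(A_j,A_i*C)$ commute. By Lemma 5.0.2, so do finite index subgroups of $\Delta_i$ and $\Delta_j$. Replace each $\Delta_i$ by the intersection of the finitely many subgroups of it that arise in this way. □

The first half of the next proof is an argument of S. Gersten [Ger] and M. Bridson [Bri1].

*Proof of Theorem* 1.0.4. Suppose that $\rho:\Gamma\to\pi_1(M)$ is nontrivial. Then $\Gamma$ has no fixed point in the universal cover $X$ of $M$. We may assume that $\Gamma$ is normal.

Let $\tau_1\in\Gamma$ belong to a transvection group of rank at most $n-3$. There are members $x_1,x_2,x_3$ of a basis, and a word $w$ in the other members, such that $\tau_1$ sends $x_1$ to $x_1w$. Define $\tau_2$ and $\tau_3$ in the same way using $x_2$ and $x_3$. The seven nonempty products of distinct $\tau_i$'s are conjugate in $\mathrm{Aut}(F_n)$. For example, $\tau_1\tau_2$ sends $x_1$ to $x_1w$ and fixes $x_2x_1^{-1}$. They therefore have the same translation length $\ell$ on $\mathcal X$.

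By the flat torus theorem [BH, II.7.1], applied in each factor of $\mathcal X$, squared translation length is a quadratic form $q$ on the abelian group $\langle\tau_1,\tau_2,\tau_3\rangle$. Thus
$$\ell^2=q(\tau_1\tau_2\tau_3)=\sum_{i<j}q(\tau_i\tau_j)-\sum_iq(\tau_i)=0 .$$
Nontrivial elements of $\pi_1(M)$ have positive translation length, so $\rho(\tau_1)=1$.

Proposition 5.0.1 now gives $r(n)$ nontrivial commuting subgroups of $\pi_1(M)$ with property (T). Each has trivial center, since otherwise a finite index subgroup of it would have $\mathbb Z$ as a direct factor [BH, II.6.12]. Their product is therefore direct. Since $\pi_1(M)$ is torsion free, it contains $\mathbb Z^{r(n)}$. □

## 6. Transvection groups with infinite image

The arguments of this section are algebraic and do not require the rank to be large.

PROPOSITION 6.0.1. *Suppose that $n\ge4$, that $\rho:\Gamma\to GL(d;\mathbb R)$ is a representation and that $\rho(T\cap\Gamma)$ is infinite for some transvection group $T$. Then:*

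1. *$\rho(\Gamma)$ contains a Heisenberg group of unipotent matrices.*
2. *If $\rho(\Gamma)$ lies in a connected semisimple real algebraic group $G$, then $G$ has real rank at least $n-2$.*

We quote two results.

THEOREM 6.0.2 ([Han1, Theorem 1.2]). *If $m\ge3$, then the inner automorphisms have virtually unipotent image in every finite dimensional complex representation of $\mathrm{Aut}(F_m)$.*

THEOREM 6.0.3 ([BPS, Theorem D]). *The rational first homology of a finite cover of a compact orientable surface is spanned by the elevations of closed curves that lie in embedded pairs of pants.*

A pair of pants in a planar surface carries a free factor of rank at most two. So if $m\ge3$ and $N$ has finite index in $F_m$, then $H_1(N;\mathbb R)$ is spanned by the elements of $N$ that lie in free factors of rank $m-1$. This use of [BPS] is taken from [Han2], where the last assertion of the next lemma is also proved; compare [FH].

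LEMMA 6.0.4. *Suppose that $m\ge3$, that $N$ is a characteristic subgroup of finite index in $F_m$, that $\Delta$ has finite index in $\mathrm{Aut}(F_m)$ and that $\zeta\in H^1(N;\mathbb R)$ is nonzero. Then some transvection in $\Delta$ acts unipotently on $H^1(N;\mathbb R)$ and does not fix $\zeta$. In particular, $\Delta$ does not fix $\zeta$.*

*Proof.* Let $V=\mathbb R[F_m/N]$, with its invariant inner product. Shapiro's lemma identifies $H^1(N;\mathbb R)$ with $H^1(F_m;V)$, equivariantly for the automorphisms that act trivially on $F_m/N$. Represent $\zeta$ by a cocycle $z:F_m\to V$.

Suppose that $F_m=A*\langle x\rangle$ and that $w\in N\cap A$. The cocycle $z\circ\tau_w-z$ vanishes on $A$ and has value $xz(w)$ at $x$. The same formula holds for every cocycle, so $(\tau_w^*-1)^2=0$.

Assume that $\zeta$ is fixed by all such $\tau_w$ that lie in $\Delta$. Each $\tau_w$ has a power in $\Delta$, so $z\circ\tau_w-z$ is always a coboundary. It is the coboundary of a vector in the fixed subspace $V^A$. Hence the span $Y$ of $z(N\cap A)$ satisfies
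$$Y\subset(1-x^{-1})V^A .$$

If $v\in V^A$ and $(1-x^{-1})v$ is orthogonal to $V^A$, then $\langle x^{-1}v,v\rangle=\|v\|^2$ and so $(1-x^{-1})v=0$. Thus no nonzero vector in $Y$ is orthogonal to $V^A$. The space $Y$ is $A$-invariant, because $z(awa^{-1})=az(w)$. For $a\in A$ and $y\in Y$, the vector $ay-y$ lies in $Y$ and is orthogonal to $V^A$. We conclude that $Y\subset V^A$. This holds for every free factor $A$ of rank $m-1$.

Let $\bar z:A\to V^A$ be the orthogonal projection of $z|A$. It is a homomorphism that agrees with $z$ on $N\cap A$. Let $a$ be a member of a basis for $A$ and choose $e>0$ with $a^e\in N$. Since $m\ge3$, the free factors of rank $m-1$ that contain $a$ generate $F_m$. By the preceding paragraph, $z(a^e)$ is fixed by $F_m$. It also lies in the image of $1-x^{-1}$, and so is zero. Hence $\bar z=0$.

We have shown that $z$ vanishes on every $N\cap A$. By Theorem 6.0.3 it vanishes on $N$, contrary to $\zeta\ne0$. □

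LEMMA 6.0.5. *If $n\ge4$, then $\rho(T\cap\Gamma)$ is virtually unipotent for every representation $\rho:\Gamma\to GL(d;\mathbb R)$ and every transvection group $T$.*

*Proof.* After inducing and complexifying, we may assume that $\rho$ is a complex representation of $\mathrm{Aut}(F_n)$. We may also assume that $T=T(x,A)$ has rank $n-1$. Let $H$ be the identity component of the Zariski closure of $\rho(T)$.

The group $\mathrm{Aut}(A)$ acts on the Lie algebra of $H$, and conjugation by $w\in A$ acts as $\mathrm{Ad}\,\rho(\tau_w)$. By Theorem 6.0.2, $\mathrm{Ad}(H)$ is unipotent. Thus $H$ is nilpotent, and is the product of a unique torus $H_s$ and a unipotent group.

Let $N$ be the characteristic subgroup of those $w\in A$ with $\rho(\tau_w)\in H$. The finitely many weights of $H_s$ in $\rho$ are permuted by $\mathrm{Aut}(A)$. Each therefore defines a homomorphism $N\to\mathbb C^\times$ that is fixed by a finite index subgroup of $\mathrm{Aut}(A)$. Its image is a finitely generated abelian group, which by Lemma 6.0.4 has no nonzero homomorphism to $\mathbb R$. The image of $N$ in $H_s$ is thus finite. Since it is also Zariski dense, $H_s$ is trivial. □

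The next lemma is the point at which the homology of a finite cover enters the representation.

LEMMA 6.0.6. *Suppose that $n\ge4$, that $T=T(x,A)$ has rank $n-1$ and that $\rho(T\cap\Gamma)$ is infinite. Let $U$ be the identity component of its Zariski closure, let $\mathfrak u$ be the real Lie algebra of $U$ and let $\Delta=\Gamma\cap\mathrm{Aut}(A)$. Then $U$ is a nontrivial unipotent group normalized by $\rho(\Delta)$. Moreover, some transvection $\tau\in\Delta$ of $A$ acts as a nontrivial unipotent on an irreducible quotient $Q$ of the $\Delta$-module $\mathfrak u$.*

*Proof.* The first assertion follows from Lemma 6.0.5. Choose a characteristic subgroup $N$ of finite index in $A$ such that $\tau_w\in\Gamma$ and $\rho(\tau_w)\in U$ for $w\in N$. The image of $N$ is Zariski dense in $U$. We therefore have a surjection of $\Delta$-modules
$$H_1(N;\mathbb R)\to\mathfrak u/[\mathfrak u,\mathfrak u]\ne0 .$$
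Let $Q$ be an irreducible quotient of the target. Apply Lemma 6.0.4 to a nonzero element of $Q^*\subset H^1(N;\mathbb R)$. □

*Proof of Proposition* 6.0.1. We may assume that $T$ has rank $n-1$, and we use the notation of Lemma 6.0.6.

*Step* 1 (the Heisenberg group). The element $\tau$ is also a transvection of $F_n$. After replacing it by a power, we may assume by Lemma 6.0.5 that $\rho(\tau)$ is unipotent. It normalizes $U$ and does not centralize it. Thus $\rho(\tau)$ and $\rho(T\cap\Gamma)\cap U$ generate a nonabelian group of unipotent matrices. Such a group is nilpotent and torsion free, and so contains the Heisenberg group.

*Step* 2 (the rank). By Lemma 6.0.5, some transvection has nontrivial unipotent image. It therefore suffices to prove the following statement for all $n\ge3$.

*If $G$ is a connected semisimple real algebraic group, and $\rho:\Gamma\to G(\mathbb R)$ sends some transvection to an element that is not semisimple, then $G$ has real rank at least $n-2$.*

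We argue by induction on $n$. The hypothesis implies that $G(\mathbb R)$ is not compact, which proves the case $n=3$.

Suppose that $n\ge4$. The given transvection has image of infinite order, so Lemma 6.0.6 applies. By a theorem of A. Borel and J. Tits [BT], there is a real parabolic subgroup $P$ of $G$ that contains the normalizer of $U$ and whose unipotent radical $R_u(P)$ contains $U$. In particular, $P$ is proper and contains $\rho(\Delta)$. Let $L=P/R_u(P)$, and let $G'$ be the quotient of $L$ by its center. Then $G'$ is connected and semisimple, and has smaller real rank than $G$.

Filter the Lie algebra of $G$ by $P$-invariant subspaces so that $R_u(P)$ acts trivially on the successive quotients. These quotients are representations of $L$. By the Jordan–Hölder theorem, $Q$ is a $\Delta$-subquotient of one of them. Since $\tau$ does not act semisimply on $Q$, its image in $L$ is not semisimple. The center of $L$ consists of semisimple elements, so the image of $\tau$ in $G'$ is not semisimple either.

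The group $\Delta$ has finite index in $\mathrm{Aut}(A)\cong\mathrm{Aut}(F_{n-1})$. By induction, $G'$ has real rank at least $n-3$. Hence $G$ has real rank at least $n-2$. □

## 7. The alternative for linear images

We first check that the bound in Theorem 1.0.1 cannot be improved. The example is the simplest of those in [GL].

*Example* 7.0.1. Let $N$ be the index two subgroup of $F_n$ that contains $a_2,\dots,a_n$. The $(-1)$-eigenspace of the covering involution on $H_1(N;\mathbb R)$ has basis $[a_i]-[a_1a_ia_1^{-1}]$, $2\le i\le n$. The stabilizer of $N$ in $\mathrm{Out}(F_n)$ acts on this space up to sign, and $a_2\mapsto a_2a_3$ acts as an elementary matrix. This gives an unbounded homomorphism from a finite index subgroup of $\mathrm{Out}(F_n)$ to $PGL(n-1;\mathbb R)$, which has real rank $n-2$.

LEMMA 7.0.2. *Suppose that $n\ge n_0$, that $\rho:\Gamma\to GL(d;\mathbb R)$ is unbounded and that $\rho(T\cap\Gamma)$ is finite for every transvection group $T$. Then the second alternative of Theorem 1.0.2 holds.*

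*Proof.* Apply Proposition 5.0.1 to the action on $GL(d;\mathbb R)/O(d)$. We obtain pairwise commuting unbounded subgroups $\Delta_1,\dots,\Delta_{r(n)}$ of $\rho(\Gamma)$ with property (T). None is virtually solvable, so each contains a free group of rank two [Tit]. These free groups commute and have trivial center, so their product is direct.

Let $H_i$ be the Zariski closure of $\Delta_i$ in $GL(d;\mathbb R)$. A subgroup with property (T) of an amenable locally compact group is bounded [BHV]. Thus $H_i$ is not amenable, and its Lie algebra contains a noncompact simple subalgebra $\mathfrak s_i$. The $\mathfrak s_i$ commute, so their sum is direct. It has real rank at least $r(n)$. □

*Proof of Theorem* 1.0.2. If some transvection group has infinite image, apply Proposition 6.0.1(1). Otherwise apply Lemma 7.0.2. □

*Proof of Corollary* 1.0.3. An infinite discrete subgroup of $GL(d;\mathbb R)$ is unbounded, and both alternatives of Theorem 1.0.2 produce a copy of $\mathbb Z^2$. This proves the first assertion.

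For the second, compose with the adjoint representation, which is a proper map. The image of a cocompact lattice contains no nontrivial unipotent element, and the bound on the rank excludes the second alternative. The image of $\Gamma$ is therefore bounded and discrete, and so is finite. □

*Proof of Theorem* 1.0.1. After composing with the adjoint representation, we may assume that the target is the group of real points of a connected semisimple algebraic group $G$. Suppose that the homomorphism is unbounded. If some transvection group has infinite image, then $G$ has real rank at least $n-2$ by Proposition 6.0.1(2). If not, then $G$ has real rank at least $r(n)\ge n-2$ by Lemma 7.0.2. □
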